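\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\sE}{\mathsf E}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B(\ell_2)}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tp}{\mathrm t}

\begin{document}

\title[$T1$ theory under H\"ormander's condition]{An operator-valued $T1$ theory under H\"ormander's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $T1$ theorem for symmetric operator-valued kernels satisfying only H\"ormander's integral conditions. For scalar and matrix kernels no symmetry is needed, so the David--Journ\'e theorem holds under H\"ormander's condition. Under the weaker symmetry $(T1)^*=T^*1$ of Hong, Liu and Mei, we show that the $T1$ theorem holds for a modulus of continuity $\omega$ if and only if $\int_0^1\omega(t)\log\log(4/t)\,dt/t<\infty$. That symmetry may itself be violated by a BMO function with values in the Matsaev ideal, and this ideal is optimal.
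\end{abstract}

\maketitle

\section{Introduction}

The $T1$ theorem of David and Journ\'e \cite{DJ} decides the $L_2$-boundedness of a Calder\'on--Zygmund operator (CZO) with a H\"older continuous kernel. Once $L_2$-boundedness is known, the $L_p$ theory needs only H\"ormander's integral condition. It is an old problem whether this condition also suffices for the $T1$ theorem; Yang \cite{Yang} records it, following Meyer, as the Calder\'on--Zygmund conjecture. For kernels with a pointwise modulus of continuity $\omega$, the condition $\int_0^1\omega(t)\log^{1/2}(e/t)\,dt/t<\infty$ was shown to be sufficient in \cite{Fig,DYY}; see also \cite{GH}. Very recently Li \cite{Li} reached the Dini condition $\int_0^1\omega(t)\,dt/t<\infty$.

Operator-valued kernels bring a second difficulty. A paraproduct with a bounded $d\times d$ matrix symbol can have norm of order $\log d$ \cite{Katz,NPTV,Mei06}, so the naive $T1$ theorem fails in infinite dimensions. Hyt\"onen and Weis \cite{HW} avoided this by strengthening the BMO condition. Hong, Liu and Mei \cite{HLM} found that for H\"older kernels the plain operator norm BMO condition is enough when $(T1)^*=T^*1$, and Hyt\"onen \cite{Hyt} extended their theorem to UMD spaces. The purpose of this paper is to find out how much regularity and how much symmetry the theorem of \cite{HLM} needs. The answer also settles the scalar problem.

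\bigskip

Let $K$ be a $\B$-valued function, locally Bochner integrable off the diagonal of $\R^n\times\R^n$. If $\mathcal E$ is $\B$ or a normed ideal in it, let $[K]_{\mathcal E}$ be the least $C$ such that, for all $x\ne x'$ and $r>0$,
\begin{gather}
\int_{r\le|x-y|\le2r}\big(\|K(x,y)\|_{\mathcal E}+\|K(y,x)\|_{\mathcal E}\big)\,dy\le C,\label{size}\\
\int_{|x-y|\ge2|x-x'|}\big(\|K(x,y)-K(x',y)\|_{\mathcal E}+\|K(y,x)-K(y,x')\|_{\mathcal E}\big)\,dy\le C.\label{hor}
\end{gather}
A \emph{modulus} is a nondecreasing subadditive function $\omega$ with $\omega(0+)=0$. We call $K$ an \emph{$\omega$-kernel} if $\|K(x,y)\|\le C|x-y|^{-n}$ and, for $|x-y|\ge2|x-x'|$,
\[
\|K(x,y)-K(x',y)\|+\|K(y,x)-K(y,x')\|\le \frac{C}{|x-y|^{n}}\,\omega\Big(\frac{|x-x'|}{|x-y|}\Big).
\]

Let $\D=\bigcup_j\D_j$ be the dyadic cubes, those of $\D_j$ having side $2^{-j}$. A \emph{H\"ormander CZO} $T$ is a family of operators $\langle 1_R,T1_Q\rangle\in\B$, additive in $Q,R\in\D$, which equals $\int_R\int_QK(x,y)\,dy\,dx$ for disjoint $Q,R$, where $[K]_{\B}<\infty$. It defines a sesquilinear form $(Tf,g)$ on $\ell_2$-valued dyadic step functions. For a scalar step function $\varphi$ of mean zero, put
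\[
\langle\varphi,T1\rangle=\lim_{l\to\infty}\langle\varphi,T1_{[-2^l,2^l)^n}\rangle;
\]
the limit exists by \eqref{hor}. The transpose $T^\tp$ is obtained by exchanging $Q$ and $R$. Its kernel is $K(y,x)$, and $T^\tp1=(T^*1)^*$. The even and odd parts $T_e=(T+T^\tp)/2$ and $T_o=(T-T^\tp)/2$ have kernels $K_e$ and $K_o$. The symmetric condition of \cite{HLM} reads $T_o1=0$.

The space $\BMO(\R^n;\mathcal E)$ is defined by $\sup_Q|Q|^{-1}\int_Q\|b-b_Q\|_{\mathcal E}^2<\infty$. The \emph{Matsaev ideal} $S_{\infty,1}$ consists of the operators whose singular values satisfy $\|a\|_{\infty,1}=\sum_{k\ge1}s_k(a)/k<\infty$. It contains every Schatten class $S_q$, $q<\infty$. Finally, $\A=L_\infty(\R^n)\overline\otimes\B$, and $\mathrm H_p^c$ is the column Hardy space of \cite{Mei07}.

\begin{theorem}\label{main}
Let $T$ be a H\"ormander CZO satisfying
\begin{align}
&\text{BMO condition:}&& T_e1\in\BMO(\R^n;\B),\quad T_o1\in\BMO(\R^n;S_{\infty,1});\label{bmo}\\
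&\text{WBP condition:}&& \sup_{Q\in\D}|Q|^{-1}\|\langle1_Q,T1_Q\rangle\|<\infty.\label{wbp}
\end{align}
Assume that $K_o=K^{(1)}+K^{(2)}$, where $[K^{(1)}]_{S_{\infty,1}}<\infty$ and $K^{(2)}$ is an $\omega$-kernel with
\begin{equation}\label{loglog}
\int_0^1\omega(t)\log\log\frac4t\,\frac{dt}t<\infty.
\end{equation}
Then $T$ is bounded on $L_2(\R^n;\ell_2)$ and on $L_2(\A)$, with a bound depending only on $n$ and the constants in the hypotheses. Moreover,
\begin{itemize}
\item $T:L_p(\A)\to\mathrm H^c_p(\R^n;\B)$ is bounded for $2<p<\infty$;
\item $T:\mathrm H^c_p(\R^n;\B)\to L_p(\A)$ is bounded for $1<p<2$.
\end{itemize}
\end{theorem}

The main theorem of \cite{HLM} is the case of a H\"older kernel with $T_o1=0$. The case $T_o1\in\BMO(\R^n;S_q)$ of \cite[Corollary 1.3]{HLM} is included as well. If $K(x,y)=K(y,x)$, nothing beyond \eqref{size} and \eqref{hor} is asked of the kernel. Both restrictions on the odd part are sharp.

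\begin{theorem}\label{sharp}
{\rm(i)} Let $\omega$ be any modulus for which \eqref{loglog} fails. There is a H\"ormander CZO with an $\omega$-kernel which satisfies \eqref{wbp} and $T1=T^*1=0$, and which is unbounded on $L_2(\R^n;\ell_2)$.

{\rm(ii)} Suppose that the $L_2$ estimate of Theorem \ref{main} holds for matrix-valued CZOs of all sizes, with a unitarily invariant norm $\|\cdot\|_{\mathcal E}$ replacing $\|\cdot\|_{\infty,1}$ in \eqref{bmo}. Then $\|a\|_{\infty,1}\le C\|a\|_{\mathcal E}$ for all $a$ of finite rank.
\end{theorem}

Thus the theorem of \cite{HLM} holds for $\omega$-kernels exactly when \eqref{loglog} does. In particular, Li's theorem does not extend to operator-valued kernels, even when $T1=T^*1=0$. For $d\times d$ matrices, on the other hand, $\|a\|_{\infty,1}\le(1+\log d)\|a\|$. So Theorem \ref{main} applies to all matrix-valued H\"ormander CZOs, without symmetry, at the optimal cost $1+\log d$. We state the case $d=1$ in its classical form.

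\begin{corollary}\label{scalar}
Let $T:C_c^\infty(\R^n)\to C_c^\infty(\R^n)'$ be continuous, with a distribution kernel that is locally integrable off the diagonal and satisfies \eqref{hor}. Then $T$ is bounded on $L_2(\R^n)$ if and only if $T1,T^*1\in\BMO(\R^n)$ and $T$ has the usual weak boundedness property on normalized bump functions.
\end{corollary}

Our results concern Hilbert spaces and do not contain the UMD theorem of \cite{Hyt}. As in \cite{HLM,Hyt}, the BMO condition is only sufficient in infinite dimensions.

\bigskip

The main obstacle is that \eqref{hor} controls the oscillations of the annular pieces of $K$ only through their sum. These oscillations might concentrate on the rare events where the martingales of $f$ and $g$ are unusually large. Lemma \ref{rare}, the central new step, rules this out by testing \eqref{hor} against a multiplicative cascade of the kind studied in \cite{KP}. Several other ingredients are borrowed. We use Figiel's telescoping \cite{Fig} and the product formula for symmetrized paraproducts from \cite{BP,HLM,Hyt}. For $K^{(2)}$ we group scales in blocks of doubling length, as in \cite{Li}. The link between paraproducts and triangular truncation comes from \cite{NPTV,Mei06}, and the role of $S_{\infty,1}$ in triangular truncation is classical \cite{GK}.

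Section 2 contains the martingale estimates. Theorems \ref{main} and \ref{sharp} are proved in Sections 3 and 4, and Corollary \ref{scalar} in the Appendix. In Sections 2 and 3, implicit constants depend only on $n$.

\section{Dyadic martingales: the main estimate}

Fix integers $j_0<N$. Let $\F_u$ be generated by $\D_u$, with conditional expectation $\E_u$. Write $f_u=\E_uf$ and $d_uf=f_{u+1}-f_u$. In this section all functions are $\F_N$-measurable and all times lie between $j_0$ and $N$. Fix $\ell_2$-valued functions $f,g$ of bounded support, and put
\[
m_i=2^n\E_i\big(|d_if|^2+|d_ig|^2\big),\qquad \mu_u=\sum_{j_0\le i\le u}m_i,\qquad \mu_{j_0-1}=0,\qquad\mu=\mu_{N-1}.
\]
Then $m_i$ is $\F_i$-measurable, $|d_if|^2+|d_ig|^2\le m_i$, and $\|\mu\|_1\le2^n(\|f\|_2^2+\|g\|_2^2)$.

Functions $\kappa_t$, $j_0\le t<N$, with values in a Banach space form a \emph{H\"ormander family} if
\begin{equation}\label{family}
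\sum_{t\le u}\|\kappa_t-\E_u\kappa_t\|\le1\quad\text{everywhere, for every }u.
\end{equation}
For stopping times $\sigma\le\tau$ we shall often use
\begin{equation}\label{qm}
\|\kappa-\E_\tau\kappa\|\le\|\kappa-\E_\sigma\kappa\|+\E_\tau\|\kappa-\E_\sigma\kappa\|.
\end{equation}
It gives $\int\|\kappa-\E_\tau\kappa\|\phi\le2\int\|\kappa-\E_\sigma\kappa\|\phi$ for every $\F_\tau$-measurable $\phi\ge0$.

\subsection{Two auxiliary results}
We use $\mu_u$ as a clock. For $s\ge0$ let $\sigma_s$ be the first $u<N$ with $\mu_u>s$, and let $\sigma_s=N$ if there is none. Put $\G_s=\F_{\sigma_s}$ and $\sE_s=\E_{\sigma_s}$. Given a H\"ormander family and an interval $J\subset[0,s]$, set
\[
w(J,s)=\sum_t1_{\{\mu_{t-1}\in J\}}\|\kappa_t-\sE_s\kappa_t\|.
\]
The event $\{\mu_{t-1}\in J\}$ belongs to $\G_s$, and $t\le\sigma_s$ on it. Hence \eqref{family} and \eqref{qm} give
\begin{equation}\label{w}
w([0,s],s)\le1_{\{\mu>s\}},\qquad w(J,s')\le w(J,s)+\sE_{s'}w(J,s)\quad(s\le s').
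\end{equation}
The letter $I$ always denotes a dyadic interval $[a,a+h)\subset[0,\infty)$, and $I'=[a',a'+h')$ is a second one. We put $W_I=w(I,a+3h)$.

\begin{lemma}\label{rare}
For each $I$ let $\zeta_I\ge0$ be $\G_{a+6h}$-measurable, with $\sE_{a+3h}\zeta_I^2\le1$. Then
\[
\sum_Ih\int W_I\zeta_I\lesssim\|\mu\|_1.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: an estimate without weights.} For $\lambda\ge3$ we claim that
\begin{equation}\label{avg}
\sum_Ih\int w(I,a+\lambda h)\le\frac{12}\lambda\|\mu\|_1 .
\end{equation}
By \eqref{w}, the term indexed by $I$ is at most $\frac4\lambda\int_{a+\lambda h/2}^{a+\lambda h}\int w(I,s)\,dx\,ds$. Fix $s$. If $s$ lies in this range and $\alpha\in I$, then $\lambda h/6<s-\alpha\le\lambda h$. So the intervals concerned lie in $[0,s]$ and overlap at most three times. Now \eqref{avg} follows from \eqref{w}, since $\int_0^\infty|\{\mu>s\}|\,ds=\|\mu\|_1$.

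\emph{Step 2: reduction to rare events.} Let $0<\delta\le1/2$ and $L\in\mathbb N$. Let $\mathcal K_L(\delta)$ be the supremum of $\sum_Ih\int_{E_I}W_I$ over all families of events such that
\[
E_I\in\G_{a+6h},\qquad\sE_{a+3h}1_{E_I}\le\delta,
\]
and $E_I=\emptyset$ except for at most $L$ values of $h$. Since $W_I\le1_{\{\mu>a+3h\}}$, we have $\mathcal K_L(\delta)\le L\delta\|\mu\|_1$. We shall prove
\begin{equation}\label{rec}
\mathcal K_L(\delta)\le C\delta\log(1/\delta)\|\mu\|_1+4\mathcal K_L(\delta^2)
\end{equation}
with an absolute constant $C$. As $4^iL\delta^{2^i}\to0$, iteration gives $\mathcal K_L(\delta)\lesssim\delta\log(1/\delta)\|\mu\|_1$, uniformly in $L$. The lemma follows from this, \eqref{avg} and monotone convergence. Indeed $\zeta_I\le2+\sum_{l\ge1}2^{l+1}1_{\{\zeta_I>2^l\}}$, and the $l$-th event is admissible with $\delta=4^{-l}$.

\emph{Step 3: a cascade.} Fix a family $(E_I)$ as above, and let $M$ be the least power of $2$ with $M\ge64\delta^{-4}$. Split the lengths $2^{\Z}$ into $\log_2M$ geometric progressions of ratio $M$. In Steps 3--5, all lengths belong to one of them. Define
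\[
B_I=1+\frac{1_{E_I}-\sE_{a+3h}1_{E_I}}{2\delta},\qquad J_I=[a+2h,a+\tfrac52h).
\]
Then $\sE_{a+3h}B_I=1$ and
\begin{equation}\label{B}
\frac12+\frac{1_{E_I}}{2\delta}\le B_I\le\frac1\delta,\qquad |B_I-1|\le\frac1\delta.
\end{equation}
Let $B_{s,h}=B_I$ if $s\in J_I$ for some $I$ of length $h$, and let $B_{s,h}=1$ otherwise. Then $B_{s,h}$ is $\G_{s+4h}$-measurable and $\sE_{s+h/2}B_{s,h}=1$. Put
\[
D_s=\prod_hB_{s,h},\qquad D_s^h=\prod_{h'<h}B_{s,h'}.
\]
At most $L$ factors differ from $1$. Since $4h\le Mh/2$, successive conditioning gives $\sE_sD_s=1$. If $s\in J_I$ then $I\subset(s-\frac52h,s-h)$, so for fixed $s$ these intervals $I$ are disjoint. The pointwise bound in \eqref{w} therefore yields
\begin{equation}\label{test}
\sum_I\int_{J_I}\int w(I,s)D_s\,dx\,ds\le\int_0^\infty\int_{\{\mu>s\}}D_s\,dx\,ds=\|\mu\|_1 .
\end{equation}

\emph{Step 4: the smaller scales average out.} For $s\in J_I$ the function $D_s^h$ is $\G_{a+3h}$-measurable, and hence so is $\gamma_I=\frac2h\int_{J_I}D_s^h\,ds$. We claim that
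\begin{equation}\label{var}
\sE_{a+2h}(\gamma_I-1)^2\le\delta^2/4 .
\end{equation}
For small $h$ we have $\gamma_I=1$. Assume \eqref{var} for all shorter intervals. The identity $D_s^h-1=\sum_{h'<h}D_s^{h'}(B_{s,h'}-1)$ gives
\[
\gamma_I-1=\sum_{h'<h}\frac{h'}h\sum_{|I'|=h',\ J_{I'}\subset J_I}\gamma_{I'}(B_{I'}-1).
\]
The inner sum has $h/(2h')$ terms, each with $a'+2h'\ge a+2h$. Each term is $\G_{a'+6h'}$-measurable and has mean zero given $\G_{a'+3h'}$. Its conditional $L_2$ norm given $\G_{a+2h}$ is at most $2/\delta$. Sorting by the residue of $a'/h'$ modulo $3$, we obtain three martingale difference sequences. Thus
\[
\big(\sE_{a+2h}(\gamma_I-1)^2\big)^{1/2}\le\sum_{h'<h}\frac{h'}h\Big(\frac{3h}{2h'}\Big)^{1/2}\frac2\delta\le\frac4{\delta\sqrt M}\le\frac\delta2,
\]
which is \eqref{var}. By Chebyshev's inequality, the event $F_I=\{\gamma_I<1/2\}\in\G_{a+3h}$ satisfies $\sE_{a+2h}1_{F_I}\le\delta^2$.

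\emph{Step 5: the estimate off $F_I$.} Fix $I$. For $s\in J_I$ let $\theta_s=1_{F_I^c}D_s^h/\gamma_I$. This function is $\G_{a+3h}$-measurable, $\theta_s\le2D_s^h$, and $\int_{J_I}\theta_s\,ds=\frac h21_{F_I^c}$. By \eqref{w} and \eqref{B},
\begin{equation}\label{gain}
\int_{E_I}W_I\theta_s\le\int w(I,s)\theta_s(1_{E_I}+\delta)\le2\delta\int w(I,s)\theta_sB_I .
\end{equation}
We now insert the factors of $D_s$ at larger scales. With $\Pi_l=\prod_{0\le i<l}B_{s,hM^i}\le\delta^{-l}$, telescoping gives
\[
\theta_sB_I\le2D_s-\sum_{l\ge1}\theta_s\Pi_l(B_{s,hM^l}-1).
\]
Let $v_l=a+hM^l/2$. Then $\theta_s\Pi_l$ is $\G_{v_l}$-measurable and $\sE_{v_l}B_{s,hM^l}=1$. Moreover, $w(I,s)$ differs by at most $w(I,v_l)$ from the $\G_{v_l}$-measurable function $\sum_t1_{\{\mu_{t-1}\in I\}}\|\sE_{v_l}\kappa_t-\sE_s\kappa_t\|$. Consequently
\[
\Big|\int w(I,s)\theta_s\Pi_l(B_{s,hM^l}-1)\Big|\le\delta^{-l-1}\int w(I,v_l)\theta_s .
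\]
Integrate \eqref{gain} over $s\in J_I$ and sum over $I$. By \eqref{test}, and by \eqref{avg} with $\lambda=M^l/2$,
\[
\sum_Ih\int_{E_I\setminus F_I}W_I\lesssim\delta\Big(1+\sum_{l\ge1}\delta^{-l-1}M^{-l}\Big)\|\mu\|_1\lesssim\delta\|\mu\|_1 .
\]
Adding the $\log_2M$ progressions produces the first term of \eqref{rec}.

\emph{Step 6: the estimate on $F_I$.} Consider only those $I$ whose length is one of the $L$ chosen values. For each half $I'$ of $I$ we have $a'+3h'\le a+2h$ and $a+3h\le a'+6h'$. So the events $E'_{I'}=F_I$ form an admissible family for $\mathcal K_L(\delta^2)$. Since $F_I\in\G_{a+3h}$, \eqref{w} gives
\[
h\int_{F_I}W_I=2h'\sum_{I'}\int_{F_I}w(I',a+3h)\le4\sum_{I'}h'\int_{E'_{I'}}W_{I'} .
\]
Summing over $I$ completes the proof of \eqref{rec}.
\end{proof}

For $\xi,\eta\in\ell_2$ let $\xi\otimes\eta$ be the rank one operator with $\tr(b\,\xi\otimes\eta)=(b\xi,\eta)$. For $z$ of finite rank put
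\[
\|z\|_*=\sup_k\frac{s_1(z)+\dots+s_k(z)}{1+\frac12+\dots+\frac1k}\le\|z\|_{S_1}.
\]
This is a norm, and summation by parts gives $|\tr(bz)|\le\sum_ks_k(b)s_k(z)\le\|b\|_{\infty,1}\|z\|_*$.

\begin{lemma}\label{area}
Let $X,Y$ be finite $\ell_2$-valued martingales starting at $0$, on a finite probability space. Suppose that $|d_iX|^2+|d_iY|^2\le e_i$, where $e_i$ is $\F_i$-measurable and $\sum_ie_i\le1$. Then $A=\sum_iX_i\otimes d_iY$ satisfies $\E\|A\|_*^4\lesssim1$.
\end{lemma}

\begin{proof}
Put $Z=(X,Y)$ and $\nu_i=\sum_{l\le i}e_l$, and ignore the steps with $e_i=0$. For a left-open dyadic interval $J\subset(0,1]$ let $Z_{J,u}=\sum_{i<u,\,\nu_i\in J}d_iZ$. Denote the final value of this martingale by $Z_J=(X_J,Y_J)$ and its maximal function by $Z_J^*$.

Among the steps with $\nu_i\in J$, those after the first have $\sum e_i\le|J|$. By the Burkholder--Davis--Gundy inequality, their maximal partial sum has $L_4$ norm $\lesssim|J|^{1/2}$. The squared norms of the first steps, over all $J$ of one length, add up to at most $1$. Hence $G_l=\sum_{|J|=2^{-l}}(Z_J^*)^2$ satisfies $\|G_l\|_2\lesssim1$.

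Let $J_-,J_+$ be the left and right halves of $J$, and define
\[
A^{(l)}=\sum_{|J|=2^{-l}}X_{J_-}\otimes Y_{J_+},\qquad R_l=\sum_{|J|=2^{-l}}\ \sum_{i:\,\nu_i\in J}(Z_{J,i},d_iZ).
\]
Then $A=\sum_{l\ge0}A^{(l)}$. Both $A^{(l)}$, with values in $S_2$, and $R_l$ are sums of martingale differences to which the first step of each $J$ contributes nothing. Their square functions are therefore at most $(2^{-l}G_l)^{1/2}$, and their $L_4$ norms are $\lesssim2^{-l/2}$. So
\[
\Theta=1+2\sum_l|R_l|+\sum_l2^{l/4}\|A^{(l)}\|_{S_2}
\]
has $\|\Theta\|_4\lesssim1$. Also $\|A^{(l)}\|_{S_1}\le\sum_{|J|=2^{-l-1}}|Z_J|^2\le1+2|R_{l+1}|\le\Theta$. For every $k$,
\[
\sum_{j\le k}s_j(A)\le\sum_l\min\big(\|A^{(l)}\|_{S_1},\sqrt k\|A^{(l)}\|_{S_2}\big)\le\Theta\sum_l\min(1,\sqrt k\,2^{-l/4}).
\]
The last sum is $\lesssim1+\log k$, so $\|A\|_*\lesssim\Theta$.
\end{proof}

\subsection{Construction of stopping times}
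For $t\le u$ put
\[
A_{t,u}=\sum_{t\le i<u}(f_i-f_t)\otimes d_ig,\qquad \widetilde A_{t,u}=\sum_{t\le i<u}d_if\otimes(g_i-g_t),
\]
and $A^\pm_{t,u}=A_{t,u}\pm\widetilde A_{t,u}$. These are martingales in $u$, and
\begin{gather}
A^+_{t,u}=(f_u-f_t)\otimes(g_u-g_t)-\sum_{t\le i<u}d_if\otimes d_ig,\label{prod}\\
A_{t,u}=A_{t,v}+A_{v,u}+(f_v-f_t)\otimes(g_u-g_v)\qquad(t\le v\le u).\label{chen}
\end{gather}
From now on, sums over $r$ run over $2^{\Z}$.

\begin{proposition}\label{key}
There are stopping times $t\le\tau_{t,r}\le N$, nondecreasing in $r$ and equal to $N$ for large $r$, with the following properties.
\begin{itemize}
\item[(i)] For $\tau=\tau_{t,r}$ we have $|f_\tau-f_t|^2+|g_\tau-g_t|^2+\|A^+_{t,\tau}\|_{S_1}+\|A^-_{t,\tau}\|_*\lesssim r^2$.
\item[(ii)] $\sum_rr^2|\{\tau_{j_0,r}<N\}|\lesssim\|\mu\|_1$.
\item[(iii)] $\sum_t\sum_rr^2\int\|\kappa_t-\E_{\tau_{t,r}}\kappa_t\|\lesssim\|\mu\|_1$ for every H\"ormander family.
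\end{itemize}
\end{proposition}

\begin{proof}
Let $\rho(t,u)=\max(|f_u-f_t|,|g_u-g_t|,\|A_{t,u}\|_*^{1/2})$. By \eqref{chen}, $\rho(t,u)\le\rho(t,v)+\rho(v,u)$. Also $\rho(i,i+1)\le m_i^{1/2}$. For $u<N$ define, with $\max\emptyset=0$,
\begin{gather*}
\xi_I(u)=1+h^{-1/2}\max\{\rho(v,v'):\sigma_{a+3h}<v\le v'\le\min(u,\sigma_{a+6h})\},\\
S_I(u)=h\,\xi_I(u)^4\,1_{\{\mu_u>a+3h\}},\qquad c(t,u)=\sum_I1_{\{\mu_{t-1}\in I\}}S_I(u).
\end{gather*}
The process $c(t,u)$, $u\ge t$, is bounded, adapted and nondecreasing, and we put $c(t,t-1)=0$. For any $r>0$ let $\tau_{t,r}$ be the first $u\in[t,N)$ with $c(t,u)>r^2$, and let $\tau_{t,r}=N$ if there is none.

The function $\xi_I=\xi_I(N-1)$ is $\G_{a+6h}$-measurable, and
\begin{equation}\label{mom}
\sE_{a+3h}\xi_I^8\lesssim1 .
\end{equation}
To see this, work on an atom of $\G_{a+3h}$. Let $X,Y$ be formed from the differences of $f,g$ with $\sigma_{a+3h}<i<\sigma_{a+6h}$. These steps have $\sum m_i\le3h$. By \eqref{chen},
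\[
h(\xi_I-1)^2\lesssim\max_u\Big(|X_u|^2+|Y_u|^2+\Big\|\sum_{i<u}X_i\otimes d_iY\Big\|_*\Big).
\]
The right side has $L_4$ norm $\lesssim h$, by Lemma \ref{area} and the inequalities of Doob and Burkholder--Davis--Gundy. This proves \eqref{mom}.

\emph{Proof of} (i). In view of \eqref{prod} and $A^-=2A-A^+$, it suffices to show
\begin{equation}\label{whitney}
\rho(t,u+1)^2+\mu_u-\mu_{t-1}\lesssim c(t,u)\qquad(t\le u<N),
\end{equation}
and to take $u=\tau-1$ when $\tau>t$. Fix a point of $\R^n$ and put $\alpha=\mu_{t-1}$. We may assume $\mu_u>\alpha$. Let $I_h=[a,a+h)$ be the dyadic interval of length $h$ containing $\alpha$, and let $p_h=a+3h$. Then $p_h<p_{2h}\le a+6h\le\alpha+6h$, and $p_h\downarrow\alpha$ as $h\to0$. If $h_0$ is the largest $h$ with $p_h<\mu_u$, then
\[
m_u\le\mu_u-\alpha\le6h_0\le6c(t,u).
\]
The steps $i\in[t,u)$ with $\mu_i=\alpha$ vanish. Group the others according to the $h\le h_0$ for which $p_h<\mu_i\le p_{2h}$. The first step of a nonempty group is $i=\sigma_{p_h}$, and it has $m_i\le6h$. The rest of the group has $\rho$-length at most $h^{1/2}\xi_{I_h}(u)$. Therefore
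\[
\rho(t,u)\lesssim\sum_{h\le h_0}h^{1/2}\xi_{I_h}(u)\le\sum_{h\le h_0}h^{1/4}c(t,u)^{1/4}\lesssim c(t,u)^{1/2}.
\]
Since $\rho(t,u+1)\le\rho(t,u)+m_u^{1/2}$, we obtain \eqref{whitney}.

\emph{Proof of} (ii). By \eqref{mom}, the sum is bounded by a constant times
\[
\int c(j_0,N-1)=\sum_hh\int_{\{\mu>3h\}}\xi_{[0,h)}^4\lesssim\sum_hh|\{\mu>3h\}|\lesssim\|\mu\|_1.
\]

\emph{Proof of} (iii). Write $o_t(\tau)=\|\kappa_t-\E_\tau\kappa_t\|$, so that $o_t(N)=0$. Comparing $\tau_{t,r}$ with $\tau_{t,r'}$ for $r/2\le r'\le r$ by \eqref{qm}, we get
\[
\sum_rr^2\int o_t(\tau_{t,r})\lesssim\int_0^\infty\!\!\int o_t(\tau_{t,r})\,dx\,d(r^2)=\sum_{t\le u<N}\int o_t(u)\big(c(t,u)-c(t,u-1)\big).
\]
The increment of $1_{\{\mu_{t-1}\in I\}}S_I$ at time $u$ is nonnegative and $\F_u$-measurable, and it vanishes unless $u\ge\sigma_{a+3h}$. By \eqref{qm} again, the last sum is at most
\[
2\sum_Ih\int1_{\{\mu_{t-1}\in I\}}\,o_t(\sigma_{a+3h})\,\xi_I^4 .
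\]
Summation over $t$ gives $2\sum_Ih\int W_I\xi_I^4$. This is $\lesssim\|\mu\|_1$ by \eqref{mom} and Lemma \ref{rare}.
\end{proof}

\section{H\"ormander CZOs: proof of Theorem \ref{main}}

We normalize all constants in the hypotheses to be at most $1$. Let $f,g$ be $\F_N$-measurable step functions with $\|f\|_2=\|g\|_2=1$. Then $\|\mu\|_1\lesssim1$ for every choice of $j_0$.

\subsection{Representation of H\"ormander CZOs}
Choose a radial Lipschitz function $\chi$ with $1_{B(0,4\sqrt n)}\le\chi\le1_{B(0,8\sqrt n)}$. Put
\[
\chi_j(x,y)=\chi(2^j(x-y)),\qquad\psi_j=\chi_j-\chi_{j+1}\ge0,\qquad K_j=K\psi_j.
\]
The function $\psi_j$ is supported where $2\sqrt n\le2^j|x-y|\le8\sqrt n$. If $x,x'$ lie in one cube of $\D_u$ and $j\le u$, then \eqref{size} gives
\begin{equation}\label{osc}
\int\|K_j(x,y)-K_j(x',y)\|_{\mathcal E}\,dy\le\int\|K(x,y)-K(x',y)\|_{\mathcal E}\,\psi_j(x,y)\,dy+C2^{j-u}[K]_{\mathcal E}.
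\end{equation}
By \eqref{hor}, the sum of the right side over all $j\le u$ is $\lesssim[K]_{\mathcal E}$.

Let $\kappa_j$ be the image under $\E_N$ of the function $x\mapsto K_j(x,\cdot)\in L_1(\R^n;\B)$. Let $T_j$ be the integral operator with kernel $K_j$, and let $k_j=\E_NT_j1$. By \eqref{osc}, $(\kappa_j)$ and $(k_j)$ are H\"ormander families up to a constant factor. So are the functions $\kappa_j^\tp$, $k_j^\tp$ formed from $K(y,x)$, and the functions $k_j^e$ formed from $K_e$. In the same way $K^{(1)}$ and $K^{(2)}$ give functions $k_j^{(1)}$ and $k_j^{(2)}$, and $(k_j^{(1)})$ is a multiple of a H\"ormander family in $S_{\infty,1}$.

Let $V_j$ be $T$ minus the integral operator with kernel $K(1-\chi_j)$, so that $V_j-V_{j+1}=T_j$. For $Q,R\in\D_j$,
\begin{equation}\label{near}
\|\langle1_R,V_j1_Q\rangle\|\lesssim|Q|,\qquad \langle1_R,V_j1_Q\rangle=0\ \text{ if }\operatorname{dist}(Q,R)>8\sqrt n\,2^{-j}.
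\end{equation}
For $Q=R$ the bound is \eqref{wbp}. For $Q\ne R$, \eqref{size} bounds $\int_Q\int_R\|K\|\chi_j$ by a multiple of $\int_Q\log(C2^{-j}/\operatorname{dist}(y,\partial Q))\,dy\lesssim|Q|$. Since $V_j$ is local, $V_j1$ makes sense, and we identify it with the $\F_N$-measurable function of its averages.

Take $j_0$ so negative that $(Tf,g)=(V_{j_0}f,g)$. Sums over $j$ run over $j_0\le j<N$. We have $(Tf,g)=\sum_j(T_jf,g)+(V_Nf_N,g_N)$. Telescoping the numbers $(V_jf_j,g_j)$, we find $(Tf,g)=\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
\begin{align*}
\mathrm I&=(V_{j_0}f_{j_0},g_{j_0})+\sum_j(V_{j+1}d_jf,d_jg),\\
\mathrm{II}&=\sum_j(T_j(f-f_j),g-g_j),\\
\mathrm{III}&=\sum_j\big[(V_{j+1}f_j,d_jg)+(T_jf_j,g-g_j)\big],\\
\mathrm{IV}&=\sum_j\big[(V_{j+1}d_jf,g_j)+(T_j(f-f_j),g_j)\big].
\end{align*}
The main parts of the last two terms are
\begin{align*}
P&=\sum_j\big[((V_{j+1}1)f_j,d_jg)+(k_jf_j,g-g_j)\big],\\
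\widetilde P&=\sum_j\big[((V^\tp_{j+1}1)d_jf,g_j)+(k^\tp_j(f-f_j),g_j)\big].
\end{align*}
By \eqref{near} and orthogonality, $|\mathrm I|\lesssim1$.

\bigskip

\noindent{\bf Estimate of $\mathrm{II}$}. Fix $j$, and write $\tau_r=\tau_{j,r}$, $f^r=f_{\tau_r}-f_j$ and $g^r=g_{\tau_r}-g_j$. By Proposition \ref{key}(i), $\|f^r\|_\infty+\|g^r\|_\infty\lesssim r$. Hence
\[
(T_j(f-f_j),g-g_j)=\sum_r\big[(T_jf^{2r},g^{2r}-g^r)+(T_j(f^{2r}-f^r),g^r)\big].
\]
Since $\E_{\tau_r}(g^{2r}-g^r)=0$, we may subtract $\E_{\tau_r}\kappa_j$ from the kernel in the first term. This gives
\[
|(T_jf^{2r},g^{2r}-g^r)|\lesssim r^2\int\|\kappa_j-\E_{\tau_r}\kappa_j\|.
\]
The second term obeys the same bound with $\kappa_j^\tp$. Proposition \ref{key}(iii) now yields $|\mathrm{II}|\lesssim1$.

\bigskip

\noindent{\bf Estimates of $\mathrm{III}-P$ and $\mathrm{IV}-\widetilde P$}. For $x\in Q\in\D_j$ let
\[
\alpha_j(x)=\sup\{|f_j(y)-f_j(x)|:\operatorname{dist}(y,Q)\le8\sqrt n\,2^{-j}\}.
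\]
The function $d_if$ is constant on the cubes of $\D_{i+1}$. So for $i<j$ and $|z|\lesssim2^{-j}$ we have $\|d_if(\cdot+z)-d_if\|_2\lesssim2^{(i-j)/2}\|d_if\|_2$. It follows that $\|\alpha_j\|_2\lesssim\sum_{-\infty<i<j}2^{(i-j)/2}\|d_if\|_2$, and hence $\sum_j\|\alpha_j\|_2^2\lesssim1$.

By \eqref{near}, the terms of $\mathrm{III}-P$ involving $V_{j+1}$ contribute $\lesssim\sum_j\|\alpha_j\|_2\|d_jg\|_2\lesssim1$. In the other terms we expand $g-g_j=\sum_r(g^{2r}-g^r)$ and argue as for $\mathrm{II}$:
\[
|(T_jf_j-k_jf_j,g-g_j)|\lesssim\sum_rr\int\alpha_j\|\kappa_j-\E_{\tau_r}\kappa_j\|.
\]
The part of this where $r<\alpha_j(x)$ is $\lesssim\|\alpha_j\|_2^2$, since $\|\kappa_j\|\lesssim1$. On the remaining part $r\alpha_j\le r^2$, and Proposition \ref{key}(iii) applies. Thus $|\mathrm{III}-P|\lesssim1$. Symmetrically, $|\mathrm{IV}-\widetilde P|\lesssim1$.

\bigskip

\noindent{\bf Estimate of $P+\widetilde P$}. We have $f_j\otimes(g-g_j)=\sum_{i\ge j}f_i\otimes d_ig-A_{j,N}$ and $V_{i+1}1+\sum_{j_0\le j\le i}k_j=V_{j_0}1$. Therefore
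\[
P=\sum_{j_0\le i<N}\int\tr\big((V_{j_0}1)\,f_i\otimes d_ig\big)-\sum_j\int\tr(k_jA_{j,N}).
\]
By \eqref{osc} and dominated convergence, $d_i(T1-V_{j_0}1)=\sum_{j<j_0}d_ik_j$, and $\sum_{-\infty<j\le i}\|d_ik_j\|\lesssim1$ pointwise. Also $\sum_{-\infty<i<N}\int|f_i||d_ig|<\infty$, because $f$ and $g$ are step functions. So replacing $V_{j_0}1$ by $T1$ changes $P$ by $o(1)$ as $j_0\to-\infty$. Treating $\widetilde P$ in the same way and separating even and odd parts, we arrive at
\begin{align*}
P+\widetilde P={}&((T1)f_{j_0},g-g_{j_0})+((T^\tp1)(f-f_{j_0}),g_{j_0})+o(1)\\
&+\int\tr\big((T_e1)A^+_{j_0,N}\big)+\int\tr\big((T_o1)A^-_{j_0,N}\big)\\
&-\sum_j\int\tr(k_j^eA^+_{j,N})-\sum_j\int\tr(k_j^{(1)}A^-_{j,N})-\sum_j\int\tr(k_j^{(2)}A^-_{j,N}).
\end{align*}
In the first line we may subtract from $T1$ and $T^\tp1$ their averages over the cubes of $\D_{j_0}$. The Cauchy--Schwarz inequality and \eqref{bmo} then bound both terms by a constant.

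For the next four terms write $A^\pm_{j,N}=\sum_r(A^\pm_{j,\tau_{2r}}-A^\pm_{j,\tau_r})$. The $r$-th summand vanishes off $\{\tau_r<N\}$ and is annihilated by $\E_{\tau_r}$. By Proposition \ref{key}(i), for any symbol $b$,
\[
\Big|\int\tr(bA^\pm_{j,N})\Big|\lesssim\sum_rr^2\int_{\{\tau_{j,r}<N\}}\|b-\E_{\tau_{j,r}}b\|_\pm ,
\]
where $\|\cdot\|_+$ is the operator norm and $\|\cdot\|_-=\|\cdot\|_{\infty,1}$. So the second line is bounded, by \eqref{bmo} and Proposition \ref{key}(ii). The sums involving $k_j^e$ and $k_j^{(1)}$ are bounded by Proposition \ref{key}(iii).

Only the sum with $k_j^{(2)}$ remains. We treat $A_{j,N}$; the argument for $\widetilde A_{j,N}$ is the same. Write $A_{j,N}=\sum_{L=1,2,4,\dots}A_j^L$, where
\[
A_j^L=\sum_{j+L\le i<j+2L}\ \sum_{j\le i'<i}d_{i'}f\otimes d_ig .
\]
The set of pairs $(i',i)$ consists of a rectangle and a triangle. As in the Rademacher--Menshov argument, the triangle splits into $\log_2L$ families of squares, the squares of one family having disjoint projections on each axis. Orthogonality and the Cauchy--Schwarz inequality give
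\[
\int\|A_j^L\|_{S_1}\le(1+\log_2L)\,\|f_{j+2L}-f_j\|_2\,\|g_{j+2L}-g_j\|_2 .
\]
The sum of this over $j$ is at most $2L(1+\log_2L)$. Moreover $\E_{j+L}A_j^L=0$, while \eqref{osc} gives $\|k_j^{(2)}-\E_{j+L}k_j^{(2)}\|\lesssim\omega(2^{-L})+2^{-L}$. Hence
\[
\sum_j\Big|\int\tr(k_j^{(2)}A_{j,N})\Big|\lesssim1+\sum_{l\ge0}(l+1)2^l\omega(2^{-2^l})\lesssim1+\int_0^1\omega(t)\log\log\frac4t\,\frac{dt}t .
\]

\subsection{Proof of Theorem \ref{main}}
Collecting the estimates and letting $j_0\to-\infty$, we obtain $|(Tf,g)|\lesssim1$. So $T$ is bounded on $L_2(\R^n;\ell_2)$. Acting column by column, it is bounded on $L_2(\A)$.

The Hardy space estimates follow by the argument of \cite[Section 3.3]{HLM}; see also \cite{HLMP,CR}. That argument shows that an $L_2(\A)$-bounded right module map whose kernel satisfies \eqref{hor} maps $\mathrm H_1^c$ to $L_1(\A)$, and it uses no other property of the kernel. We apply it to $T$ and $T^*$, and conclude by the interpolation and duality theorems of \cite{Mei07}. \qed

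\section{Lacunary CZOs: proof of Theorem \ref{sharp}}

\subsection{A family of model operators}
Take an even Schwartz function $\phi$ with $\widehat\phi(\xi)=1$ for $|\xi|\le1/3$ and $\widehat\phi(\xi)=0$ for $|\xi|\ge1/2$. Put $\phi_j=4^{jn}\phi(4^j\cdot)$ and $U(x)=\operatorname{diag}(e^{\mathrm i4^ux_1})_{1\le u\le d}$. Let $c_j$, $j\in\Z$, be $d\times d$ matrices, almost all zero, such that $c_j(u,v)=0$ unless $u\ne v$ and $\max(u,v)\ge j$. Define
\[
Tf=\sum_jb_j\,(\phi_j*f),\qquad b_j=Uc_jU^* .
\]
We record four properties of $T$.

(a) \emph{Kernel.} Suppose that $\|c_j\|\le1$ and $\|b_j(x)-b_j(x')\|\le\varpi(4^j|x-x'|)$ for a modulus $\varpi$ with $\varpi(t)\ge t$. We have $\varpi(\lambda t)\le(1+\lambda)\varpi(t)$, $\sum_j(1+4^j|z|)|\phi_j(z)|\lesssim|z|^{-n}$ and $\sum_j|\nabla\phi_j(z)|\lesssim|z|^{-n-1}$. So $\sum_jb_j(x)\phi_j(x-y)$ is a $\varpi$-kernel, with a constant depending only on $n$. The same holds with the trace norm throughout.

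(b) \emph{Action on $1$.} We have $T1=U(\sum_jc_j)U^*$. All frequencies of $b_j$ have modulus at least $\frac344^j$, so $\phi_j*b_j=0$ and $T^*1=0$.

(c) \emph{Weak boundedness.} Suppose $\|c_j\|\le1$, and let $Q$ be a cube of side $\ell$. If $4^j\ell\le1$, then $|\phi_j*1_Q|\lesssim(4^j\ell)^n$. If $4^j\ell>1$, then
\[
\int_Q|1-\phi_j*1_Q|+\Big\|\int_Qb_j\Big\|\lesssim\frac{|Q|}{4^j\ell}.
\]
For the second term, integrate $b_j$ entrywise in $x_1$. The entries of the primitive with $\max(u,v)=k$ have Hilbert--Schmidt norm $\lesssim4^{-k}$, and only $k\ge j$ occurs. Summing over $j$ gives $\|\langle1_Q,T1_Q\rangle\|\lesssim|Q|$.

(d) \emph{Lower bound.} Let $f=\varphi\,U\sum_ve_v$, where $\widehat\varphi$ is supported in a small ball about $0$. Then $\phi_j*f=\varphi\,U\sum_{v<j}e_v$. Computing $(Tf,f)$, we get
\[
\|T\|\ge\frac1d\Big|\sum_j\sum_u\sum_{v<j}c_j(u,v)\Big|.
\]

For a matrix $c$ with zero diagonal, let $c^{[j]}$ be the part of $c$ where $\max(u,v)=j$. Then $\|c^{[j]}\|_{S_1}\le2\|c\|$, and $Uc^{[j]}U^*$ is Lipschitz in trace norm with constant $\lesssim4^j\|c\|$. For $c_j=c^{[j]}$, the sum in (d) is $\sum_{v<u}c(u,v)$.

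\subsection{Proof of Theorem \ref{sharp}(i)}
For $l\ge1$ let $t_l=4^{-3\cdot2^l}$ and $\beta_l=2^l(\omega(t_l)-\omega(t_{l+1}))$. The failure of \eqref{loglog} gives $\sum_ll2^l\omega(t_l)=\infty$. Since $\omega(t_l)=\sum_{k\ge l}2^{-k}\beta_k$, also $\sum_ll\beta_l=\infty$. Choose $0\le\varepsilon_l\le\beta_l$ with
\[
\sum_l\varepsilon_l\le1,\qquad\sum_ll\varepsilon_l=\infty .
\]
For instance, take disjoint finite sets of indices, the $i$-th lying in $[2^i,\infty)$, and arrange that $\sum l\varepsilon_l=1$ on each. The modulus
\[
\varpi(t)=t+\sum_l\varepsilon_l2^{-l}\min(1,4^{2^{l+1}}t)
\]
satisfies the Dini condition because $\sum\varepsilon_l\le1$. It is also bounded by a multiple of $\omega$ on $(0,1]$. Indeed, the terms with $t_l\le t$ add up to at most $\omega(t)$. If $t_l>t$, subadditivity gives $\omega(t_l)t\le2\omega(t)t_l$, so the $l$-th term is at most $2\cdot4^{-2^l}\omega(t)$. Likewise $\omega(1)t\le2\omega(t)$.

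Let $d=2^p$. Let $\Gamma$ be the Hilbert matrix, with entries $1/(u-v)$ off the diagonal and $0$ on it, so that $\|\Gamma\|\le\pi$. For $1\le l\le p$ split $\{1,\dots,d\}$ into consecutive blocks $B$ of length $2^l$, and let $\Gamma_B$ be the compression of $\Gamma$ to $B$. Let $B(j,l)$ be the block of length $2^l$ containing $j+2^l$, taken to be empty if there is none. Put
\[
c=\sum_{l\le p}\varepsilon_l\sum_{|B|=2^l}\Gamma_B,\qquad c_j'=\sum_{l\le p}\varepsilon_l2^{-l}\Gamma_{B(j,l)},\qquad c_j=c^{[j]}-c_j' .
\]
Then $\|c\|\le\pi$, $\|c_j'\|\le\pi$ and $B(j,l)\subset(j,j+2^{l+1})$. So the $c_j$ define a model operator $T^{(p)}$, and the hypotheses of (a) and (c) hold up to an absolute constant.

Each block of length $2^l$ equals $B(j,l)$ for exactly $2^l$ integers $j$. Hence $\sum_jc_j=0$, and $T^{(p)}1=(T^{(p)})^*1=0$ by (b). The matrices $c_j'$ contribute nothing in (d), because their entries have $v>j$. Thus
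\[
\|T^{(p)}\|\ge\sum_{l\le p}\varepsilon_l2^{-l}\sum_{1\le v<u\le2^l}\frac1{u-v}\gtrsim\sum_{l\le p}l\varepsilon_l\longrightarrow\infty .
\]
The direct sum of the $T^{(p)}$ has a $\varpi$-kernel, which is both a H\"ormander kernel and an $\omega$-kernel. It has all the required properties. \qed

\subsection{Proof of Theorem \ref{sharp}(ii)}
Normalize the norm so that $\|\cdot\|\le\|\cdot\|_{\mathcal E}$, and let $a$ have rank less than $d$. Let $V$ be the $d\times d$ matrix with entries $1/d$ below the diagonal and $0$ elsewhere. Its nonzero singular values are
\[
s_k(V)=\Big(2d\sin\frac{(2k-1)\pi}{4d-2}\Big)^{-1}\ge\frac1{2\pi k},\qquad1\le k<d.
\]
Take the matrix with the singular values of $a$ and the singular vectors of $V$, and delete its diagonal. The resulting matrix $c$ satisfies $\|c\|_{\mathcal E}\le2\|a\|_{\mathcal E}$ and
\[
\frac1d\sum_{v<u}c(u,v)=\tr(cV^*)=\sum_ks_k(a)s_k(V)\ge\frac{\|a\|_{\infty,1}}{2\pi}.
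\]
Consider the model operator with $c_j=c^{[j]}$. By (a) and (c), $[K]_{S_1}$ and the WBP constant are $\lesssim\|a\|_{\mathcal E}$. By (b), $T^*1=0$ and $\|T1(x)\|_{\mathcal E}\le2\|a\|_{\mathcal E}$ for all $x$. The assumed estimate gives $\|T\|\le C\|a\|_{\mathcal E}$, while (d) gives $\|T\|\ge\|a\|_{\infty,1}/(2\pi)$. \qed

\section{Appendix}

Here we pass from step functions to the distributional formulation.

\begin{proof}[Proof of Corollary \ref{scalar}]
Necessity is classical. For sufficiency, normalize the constants in the hypotheses to be at most $1$.

We first check \eqref{size}. Cover the annulus $r\le|x-y|\le2r$ by boundedly many balls $B$ of radius $r/100$ that meet it. Let $\varphi,\psi$ be nonnegative bumps of integral $1$, adapted to $B(x,r/100)$ and $B$ respectively. Put $F(y)=\int K(x',y)\varphi(x')\,dx'$. The two halves of \eqref{hor} give
\[
\int_B|K(x,y)-F(y)|\,dy\le1,\qquad |F(y)-(T\psi,\varphi)|\lesssim r^{-n}\quad(y\in B).
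\]
Weak boundedness gives $|(T\psi,\varphi)|\lesssim r^{-n}$. So $\int_B|K(x,y)|\,dy\lesssim1$, and the transposed estimate is symmetric.

Let $P_\varepsilon$ be a standard even mollifier supported in $B(0,\varepsilon)$, and put $T^\varepsilon=P_\varepsilon TP_\varepsilon$. Its smooth kernel $K^\varepsilon$ is $O(\varepsilon^{-n})$ for $|x-y|\le20\varepsilon$, by weak boundedness. For $|x-y|>2\varepsilon$ it is an average of translates of $K$. Hence $K^\varepsilon$ satisfies \eqref{size} uniformly. The part of the integral \eqref{hor} where $|x-y|\ge\max(4|x-x'|,8\varepsilon)$ is controlled by averaging \eqref{hor} for $K$, and the rest by the two size bounds. Also $T^\varepsilon1=P_\varepsilon T1$ and $(T^\varepsilon)^*1=P_\varepsilon T^*1$ are bounded in BMO.

It remains to check \eqref{wbp}, which is clear for cubes of side at most $\varepsilon$. For a larger cube $Q$, let $\psi$ be a bump adapted to $Q$ with $\int\psi=|Q|$. Let $\eta$ be a bump at the same scale that equals $1$ on $10\sqrt n\,Q$. Then
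\begin{align*}
(T^\varepsilon1_Q,1_Q)={}&(T^\varepsilon\eta,\psi)+(T^\varepsilon1,1_Q-\psi)\\
&-(T^\varepsilon(1-\eta),1_Q-\psi)-(T^\varepsilon(\eta-1_Q),1_Q).
\end{align*}
The four terms are $O(|Q|)$ by weak boundedness, the BMO condition, \eqref{hor} and \eqref{size}, respectively. Theorem \ref{main}, with $K^{(2)}=0$, gives $\sup_\varepsilon\|T^\varepsilon\|\lesssim1$. Since $(T^\varepsilon f,g)\to(Tf,g)$ for test functions $f,g$, the operator $T$ is bounded.
\end{proof}

\end{document}
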